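\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\G}{\mathbb{G}}
\def\O{{\mathcal O}}
\def\sP{{\mathcal P}}
\def\sQ{{\mathcal Q}}
\def\sL{{\mathcal L}}
\newcommand{\Corr}{\operatorname{Corr}}
\newcommand{\Ktop}{K_{\mathrm{top}}}

\begin{document}

\title{$K$-theory and small flops}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that any two small resolutions of a variety have the same integral algebraic $K$-theory and, if they are crepant and projective, Mukai lattices which are Hodge isometric after inverting $2$.
\end{abstract}

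\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}

Bondal and Orlov \cite{BO} and Kawamata \cite{Ka} conjectured that smooth varieties related by a flop have equivalent derived categories. Bridgeland \cite{Br} proved this for threefolds. In higher dimension most progress has relied on explicit local models. For stratified Mukai and Atiyah flops of type A, Cautis \cite{C} described the kernel as the pushforward of a line bundle from an open part of the fibre product, building on \cite{CKL}. Rampazzo and Zhang \cite{RZ} recently classified simple flops, proved that they preserve rational Chow motives, and proved the conjecture for them up to dimension fifteen. Two neighbouring conjectures have turned out to be false \cite{HS, ZZ}.

The description in \cite{C} suggests a general question. If a kernel is known to give an equivalence over a large open set, what can be said about its extensions? We answer this for additive invariants, in any dimension and with no assumption on the local structure of the flop. Over a large enough open set the answer is that \emph{every} extension induces an isomorphism, with integer coefficients.

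This falls short of the conjecture. We construct no new derived equivalence. What we prove is a consequence that the conjecture predicts, for a class of flops defined only by a dimension inequality.

\subsection{Small resolutions}

Let $Y$ be a quasi-projective complex variety. Let $X_1$ and $X_2$ be smooth varieties of dimension $n$ with projective maps $f_i: X_i \rightarrow Y$. Call a closed subset $B \subset Y$ {\bf negligible} if
$$\dim \left( f_i^{-1}(B) \times_B f_i^{-1}(B) \right) < n \quad \text{for } i = 1,2.$$
We write $Y^o = Y \setminus B$ and $X_i^o = f_i^{-1}(Y^o)$. A {\bf kernel over $Y$} is an object of $D^bCoh(X_1 \times X_2)$ supported on $X_1 \times_Y X_2$.

\begin{Theorem}\label{thm:main}
Suppose that $B$ is negligible and that $\sP$ is a kernel over $Y$ whose restriction to $X_1^o \times X_2^o$ has an inverse kernel over $Y^o$.
\begin{enumerate}
\item The class of $\sP$ in the Grothendieck group of $X_1 \times_Y X_2$ is invertible under convolution. Consequently $\sP$ induces an isomorphism on every additive invariant. For example, it induces isomorphisms $K_m(X_1) \cong K_m(X_2)$ for all $m$.
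\item Suppose also that $Y$ is projective and that $\omega_{X_1}$ and $\omega_{X_2}$ are pullbacks of the same line bundle on $Y$. Then, after inverting $2$, the class of $\sP$ can be corrected over $B$ so that it induces a Hodge isometry of Mukai lattices
$$\Ktop^*(X_1)[\tfrac12] \xrightarrow{\sim} \Ktop^*(X_2)[\tfrac12].$$
\end{enumerate}
\end{Theorem}

A resolution $f: X \rightarrow Y$ is {\bf small}, in the sense of Goresky and MacPherson \cite{GM}, if for each $d > 0$ the locus in $Y$ where the fibre has dimension $d$ has codimension greater than $2d$. This is stronger than being an isomorphism in codimension one. Examples include the two sides of a threefold flop, of a standard flop and of a stratified Atiyah flop, as well as Zelevinsky's resolutions of Schubert varieties \cite{Z}. All our resolutions are projective morphisms.

\begin{Corollary}\label{cor:small}
Let $X_1$ and $X_2$ be small resolutions of $Y$. The structure sheaf of the closure of the graph of $X_1 \dashrightarrow X_2$ induces an isomorphism on every additive invariant. It also induces isomorphisms
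$$G_m(f_1^{-1}(C)) \cong G_m(f_2^{-1}(C))$$
for all $m$ and all closed $C \subset Y$. If $Y$ is normal, Gorenstein and projective then the Mukai lattices of $X_1$ and $X_2$ are Hodge isometric after inverting $2$.
\end{Corollary}

Here $G_m$ is the $K$-theory of coherent sheaves. Theorem \ref{thm:integral} shows that one need not invert $2$ after multiplying by a suitable elliptic curve.

That small resolutions have the same cohomology is due to Goresky and MacPherson \cite{GM}. Rational Chow motives of semismall maps were determined by de Cataldo and Migliorini \cite{dCM}, and P\u{a}durariu \cite{P} studies a rational intersection $K$-theory. For the stratified flops of type A, Namikawa \cite{N2} showed that the fibre product gives an isomorphism of Grothendieck groups, and Fu and Wang \cite{FW} treated the Chow motives of stratified Mukai flops. For the integral cohomology of $K$-equivalent varieties see \cite{SS}. Our proof combines the dimension count used in \cite{dCM} with the familiar technique of lifting isomorphisms of motives through a nilpotent ideal.

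\subsection{Outline}

Section \ref{sec:prelim} sets up convolution and its behaviour with respect to dimension of support. Section \ref{sec:ext} proves part (1) of Theorem \ref{thm:main}. Section \ref{sec:euler} deals with the Euler pairing. Section \ref{sec:remarks} returns to stratified flops and shows that the inequality defining negligible sets cannot be relaxed.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

All schemes are quasi-projective over $\C$ and all functors are derived. For $i,j \in \{1,2\}$ let $\Corr(X_i,X_j)$ be the Grothendieck group of the category of bounded coherent complexes on $X_i \times X_j$ supported on $X_i \times_Y X_j$. By d\'evissage
$$\Corr(X_i,X_j) = G_0(X_i \times_Y X_j).$$
The supports are proper over each factor. Hence the convolution
$$\sQ * \sP = \pi_{13*}(\pi_{12}^* \sP \otimes \pi_{23}^* \sQ)$$
of two kernels over $Y$ is again a kernel over $Y$. It induces an associative product on classes, which we write $QP$. The identity $1 \in \Corr(X_i,X_i)$ is the class of $\O_\Delta$. By flat base change, restriction to $Y^o$ respects products. We denote it by $P \mapsto P^o$.

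\subsection{Additive invariants}\label{sec:additive}

A kernel $\sP$ over $Y$ defines a functor $\Phi_\sP$ between the dg categories of perfect complexes on $X_i$ and $X_j$. An additive invariant $E$ is a Morita invariant functor from dg categories to an additive category which takes semiorthogonal decompositions to direct sums (see \cite{T}). Algebraic $K$-theory, topological $K$-theory, Hochschild homology and cyclic homology are examples.

We use only the following property: an exact triangle of kernels $\sP' \rightarrow \sP \rightarrow \sP''$ gives
$$E(\Phi_\sP) = E(\Phi_{\sP'}) + E(\Phi_{\sP''}).$$
Thus $E(\Phi_\sP)$ depends only on $[\sP] \in \Corr(X_i,X_j)$, and it is an isomorphism whenever $[\sP]$ is invertible.

For closed $C \subset Y$, kernels over $Y$ preserve the condition of being supported over $C$. So the same conclusion holds for the categories of complexes supported on $f_i^{-1}(C)$. By d\'evissage their algebraic $K$-groups are $G_m(f_i^{-1}(C))$.

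\subsection{The dimension filtration}

For a scheme $Z$ let $F_k G_0(Z)$ be the subgroup generated by the classes $[\O_V]$ of subvarieties of dimension at most $k$. It contains the class of any sheaf whose support has dimension at most $k$, it is preserved by proper pushforward, and it is zero for $k < 0$. The rule $[V] \mapsto [\O_V]$ defines a surjection
\begin{equation}\label{eq:chow}
CH_k(Z) \rightarrow F_k G_0(Z)/F_{k-1} G_0(Z)
\end{equation}
which commutes with flat pullback (see \cite[Example 15.1.5]{F}).

The next lemma is standard. We include the proof because we need it with supports and without denominators.

\begin{Lemma}\label{lem:gysin}
Let $\iota: M \rightarrow M'$ be a closed embedding of smooth varieties of codimension $c$ and let $Z' \subset M'$ be closed. Put $Z = Z' \cap M$. Then the derived pullback $\iota^*: G_0(Z') \rightarrow G_0(Z)$ takes $F_k$ to $F_{k-c}$.
\end{Lemma}
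\begin{proof}
Let $p: N \rightarrow Z$ be the restriction of the normal bundle of $M$ and let $s$ be its zero section. We first check that
\begin{equation}\label{eq:bundle}
F_k G_0(N) = p^* F_{k-c} G_0(Z).
\end{equation}
The right side is clearly contained in the left. The map $p^*: CH_{k-c}(Z) \rightarrow CH_k(N)$ is onto by \cite[Proposition 1.9]{F}. By (\ref{eq:chow}), every class in $F_k G_0(N)$ therefore agrees with a class in $p^* F_{k-c} G_0(Z)$ modulo $F_{k-1} G_0(N)$. Induction on $k$ gives (\ref{eq:bundle}). Since $s^* p^*$ is the identity, $s^*$ takes $F_k G_0(N)$ to $F_{k-c} G_0(Z)$.

Now let $V \subset Z'$ be a subvariety of dimension at most $k$. Deformation to the normal cone gives
$$\iota^* [\O_V] = s^* [\O_C],$$
where $C \subset N$ is the normal cone of $V \cap M$ in $V$. As $\dim C \le k$, the result follows.
\end{proof}

\begin{Corollary}\label{cor:conv}
Let $Z \subset X_i \times_Y X_i$ be a closed subset such that $(x,x') \in Z$ and $(x',x'') \in Z$ imply $(x,x'') \in Z$. Then convolution defines a product on $G_0(Z)$ and
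$$F_a G_0(Z) \cdot F_b G_0(Z) \subset F_{a+b-n} G_0(Z).$$
\end{Corollary}
\begin{proof}
Convolution is a composition of three operations. The first is the external product, which takes $F_a \times F_b$ to $F_{a+b} G_0(Z \times Z)$. The second is pullback along the embedding $X_i^3 \rightarrow X_i^4$ that repeats the middle coordinate. This embedding has codimension $n$, so by Lemma \ref{lem:gysin} we land in $F_{a+b-n}$. The third is pushforward along $\pi_{13}$. On the support in question this is a proper map with image in $Z$, so it preserves the filtration.
\end{proof}

\section{Extending kernels}\label{sec:ext}

From now on $B \subset Y$ is negligible. Let $I_i \subset \Corr(X_i,X_i)$ be the two-sided ideal of classes $K$ with $K^o = 0$.

\begin{Proposition}\label{prop:nil}
The restriction maps $\Corr(X_i,X_j) \rightarrow \Corr(X_i^o,X_j^o)$ are surjective, and $I_i^{n+1} = 0$.
\end{Proposition}
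\begin{proof}
Put $Z_{ij} = f_i^{-1}(B) \times_B f_j^{-1}(B)$. The localization sequence
$$G_0(Z_{ij}) \rightarrow G_0(X_i \times_Y X_j) \rightarrow G_0(X_i^o \times_{Y^o} X_j^o) \rightarrow 0$$
gives surjectivity. It also shows that $I_i$ is the image of $G_0(Z_{ii})$, under a map which respects convolution.

Since $B$ is negligible, $G_0(Z_{ii}) = F_{n-1} G_0(Z_{ii})$. By Corollary \ref{cor:conv} a product of $m$ elements of this group lies in $F_{n-m} G_0(Z_{ii})$. For $m = n+1$ this is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(1)]
Let $P = [\sP]$. By assumption $P^o$ is invertible. Using Proposition \ref{prop:nil}, choose $Q \in \Corr(X_2,X_1)$ with $Q^o = (P^o)^{-1}$. Then
$$QP = 1 + K_1 \quad \text{and} \quad PQ = 1 + K_2$$
with $K_i \in I_i$. Both $K_i$ are nilpotent, so $QP$ and $PQ$ are invertible. Hence $P$ has a left and a right inverse. Explicitly,
$$P^{-1} = \sum_{m=0}^n (1 - QP)^m Q.$$
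The statement about additive invariants follows from section \ref{sec:additive}.
\end{proof}

\begin{Lemma}\label{lem:small}
If $X_1$ and $X_2$ are small resolutions of $Y$ then every closed subset $B \ne Y$ is negligible.
\end{Lemma}
\begin{proof}
Let $B_d \subset B$ be the locus where the fibre of $f_i$ has dimension $d$. The part of $X_i \times_Y X_i$ over $B_d$ has dimension at most $\dim B_d + 2d$. For $d > 0$ this is less than $n$ by smallness. For $d = 0$ it is less than $n$ because $B \ne Y$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:small}]
Choose $B \ne Y$ so that both $f_i$ are isomorphisms over $Y^o$. Over $Y^o$ the closure of the graph is the graph of an isomorphism, so its structure sheaf is an invertible kernel there. Lemma \ref{lem:small}, Theorem \ref{thm:main}(1) and section \ref{sec:additive} give the first two claims.

If $Y$ is normal and Gorenstein then $\omega_{X_i} \cong f_i^* \omega_Y$, because a small resolution contracts no divisor. So the last claim follows from Theorem \ref{thm:main}(2), which we prove next.
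\end{proof}

\section{The Euler pairing}\label{sec:euler}

In this section $Y$ is projective and $\omega_{X_i} \cong f_i^* \sL$ for one line bundle $\sL$ on $Y$.

\subsection{Adjoint classes}

For a kernel $\sP$ over $Y$ on $X_i \times X_j$, let $\sP^\dagger$ be the kernel of the right adjoint of $\Phi_\sP$. It is $\sP^\vee \otimes \omega_{X_i}[n]$, viewed on $X_j \times X_i$ \cite[Proposition 5.9]{H}. This defines an additive map
$$\Corr(X_i,X_j) \rightarrow \Corr(X_j,X_i), \qquad P \mapsto P^\dagger$$
which commutes with restriction to $Y^o$.

\begin{Lemma}\label{lem:dagger}
We have $(QP)^\dagger = P^\dagger Q^\dagger$ and $P^{\dagger\dagger} = P$.
\end{Lemma}
\begin{proof}
The first identity already holds for kernels, by Grothendieck duality. For the second, note that
$$\sP^{\dagger\dagger} \cong \sP \otimes (\omega_{X_i}^{-1} \boxtimes \omega_{X_j}).$$
The line bundle on the right is trivial on $X_i \times_Y X_j$. So it acts trivially on $G_0(X_i \times_Y X_j)$.
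\end{proof}

Call $P$ {\bf unitary} if $P^\dagger P = 1$ and $P P^\dagger = 1$. The class of an invertible kernel is unitary, since the inverse of such a kernel is its adjoint.

The Mukai lattice of $X_i$ is the group $\Ktop^*(X_i)$ with two structures. One is the Euler pairing $\chi(a,b)$, the pushforward of $a^\vee \cdot b$ to a point. The other is the Hodge structure, that is, the grading of $\Ktop^*(X_i) \otimes \C \cong \bigoplus H^{p,q}(X_i)$ by $p-q$.

A class $P \in \Corr(X_i,X_j)$ acts on topological $K$-theory. It preserves the Hodge structures because its Chern character is algebraic. Serre duality gives $\chi(Pa,b) = \chi(a,P^\dagger b)$. So a unitary class induces a Hodge isometry.

\subsection{Correcting the kernel}

\begin{proof}[Proof of Theorem \ref{thm:main}(2)]
The class $P^o$ is unitary, so $K := P^\dagger P - 1$ lies in $I_1$. By Lemma \ref{lem:dagger} we have $K^\dagger = K$, and by Proposition \ref{prop:nil} we have $K^{n+1} = 0$. Set
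$$R = \sum_{m=0}^n \binom{2m}{m} \left( -\frac{K}{4} \right)^m \in \Corr(X_1,X_1)[\tfrac12].$$
This is the binomial series for $(1+K)^{-1/2}$. Thus $R^\dagger = R$ and $R(1+K)R = 1$.

Let $U = PR$. Then $U^\dagger U = R(1+K)R = 1$. Moreover $U$ is invertible, because $R$ is invertible and $P$ is invertible by part (1). Hence $U$ is unitary. Finally $R^o = 1$, so $U - P$ is supported over $B$.
\end{proof}

\subsection{An integral version}

The role of $\frac12$ above can be played by any class $u$ which commutes with $K$ and satisfies $u + u^\dagger = 1$. An elliptic curve with an automorphism of order three supplies such a class.

\begin{Theorem}\label{thm:integral}
Let $E$ be the elliptic curve with $j$-invariant $0$. Under the hypotheses of Theorem \ref{thm:main}(2) there is a Hodge isometry
$$\Ktop^*(X_1 \times E) \xrightarrow{\sim} \Ktop^*(X_2 \times E)$$
induced by a Fourier-Mukai functor.
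\end{Theorem}
\begin{proof}
{\bf Step 1.} We construct $u$. The group $\Ktop^*(E)$ is $H^*(E,\Z)$. Let $g$ be the operator induced by an automorphism of order three fixing the origin $o \in E$. Its adjoint is $g^{-1}$. The sum $g + g^\dagger$ acts by $2$ on $H^0 \oplus H^2$ and by $-1$ on $H^1$.

Let $e$ be the operator induced by $\O_o \boxtimes \O_E$. It sends $a$ to $\operatorname{rank}(a)[\O_E]$, so it is the projection onto $H^0$. On $H^0 \oplus H^2$ the Euler pairing is $\chi((r,d),(r',d')) = rd' - dr'$. Hence $e^\dagger$ is the projection onto $H^2$. It follows that
$$u := 3e - g \quad \text{satisfies} \quad u + u^\dagger = 1.$$

{\bf Step 2.} Since $\Ktop^*(E)$ is free, $\Ktop^*(X_i \times E) = \Ktop^*(X_i) \otimes \Ktop^*(E)$. Let $P$ and $K = P^\dagger P - 1$ act on the first factor and let $u$ act on the second. The operators $K$ and $u$ generate a commutative ring $A$. It is stable under taking adjoints and its elements are induced by kernels.

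Suppose that $r \in A$ is a unit and that
$$r^\dagger (1+K) r = 1 + k \quad \text{with } k \in K^m A.$$
This holds for $r = 1$ and $m = 1$. Note that $k^\dagger = k$ and that $k$ is nilpotent. The element $r' = r(1 - uk)$ is again a unit, and
$$r'^\dagger (1+K) r' = (1 - u^\dagger k)(1+k)(1 - uk) \equiv 1 + (1 - u - u^\dagger)k = 1 \pmod{k^2 A}.$$
So we may replace $m$ by $2m$. Since $K^{n+1} = 0$, after finitely many steps we obtain a unit $r$ with $r^\dagger (1+K) r = 1$.

The operator $Pr$ is then invertible and satisfies $(Pr)^\dagger (Pr) = 1$. It is induced by an integral combination of classes of kernels, and any such combination is the class of a single kernel.
\end{proof}

\section{General remarks}\label{sec:remarks}

\subsection{Stratified Atiyah flops}

Let $X_1$ and $X_2$ be the one parameter deformations of $T^* \G(k,N)$ and $T^* \G(N-k,N)$ studied in \cite{C}, and let $Y$ be their common contraction. Here $n = 2k(N-k)+1$. Take $B$ to be the central fibre of $Y \rightarrow \mathbb{A}^1$. Both maps $f_i$ are isomorphisms away from $B$. The set $f_i^{-1}(B) \times_B f_i^{-1}(B)$ is, up to a sign in one factor, the union of the conormal bundles of the $GL_N$-orbits on the square of a Grassmannian. So it has dimension $n-1$ and $B$ is negligible.

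By Theorem \ref{thm:main}(1), every kernel over $Y$ which is a line bundle on the graph away from $B$ gives an isomorphism on all (non-equivariant) additive invariants. This applies to the pushforward of \emph{any} line bundle from the open set used in \cite{C}, and to the structure sheaf of the fibre product. For $(k,N) = (2,4)$ Namikawa \cite{N2} showed that the latter is not an equivalence. So one cannot conclude in Theorem \ref{thm:main} that $\Phi_\sP$ is an equivalence. This also explains why bijectivity on $K$-theory cannot single out the line bundle found in \cite{C}.

\subsection{The dimension bound}

The strict inequality in the definition of a negligible set is needed. Consider the Mukai flop between $X_1 = T^* \p^d$ and $X_2 = T^* (\p^d)^\vee$ with $d \ge 2$, and let $B$ be the vertex of $Y$. The fibres $S_i = f_i^{-1}(B)$ are the zero sections, so $\dim (S_i \times S_i) = 2d = n$. The closure $\Gamma$ of the graph is the blowup of either zero section. Namikawa \cite{N1} proved that $\O_\Gamma$ does not give an equivalence. The failure is already visible in $K$-theory.

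\begin{Proposition}
The class $[\O_\Gamma] \in \Corr(X_1,X_2)$ is not invertible.
\end{Proposition}
\begin{proof}
The fibre product $X_1 \times_Y X_2$ has dimension $n$. By Lemma \ref{lem:gysin}, as in Corollary \ref{cor:conv}, every class in $\Corr(X_i,X_j)$ takes $F_m G_0(S_i)$ to $F_m G_0(S_j)$. An invertible class must therefore act by $\pm 1$ on the top graded pieces $\Z [S_1] \rightarrow \Z [S_2]$.

For $\O_\Gamma$ we compute this action with the excess intersection formula. The fibre of $\Gamma \rightarrow X_2$ over a point of $S_2$ is a hyperplane $H \subset S_1$. Along $H$ the excess bundle is the quotient of $\Omega_{\p^d}|_H$ by the conormal bundle of $H$, which is $\Omega_H$. So $[S_1]$ is sent to
$$\left( \int_H c_{d-1}(\Omega_H) \right) [S_2] = (-1)^{d-1} d \, [S_2],$$
and $d \ge 2$.
\end{proof}

\subsection{What is not proved}

We do not know whether Theorem \ref{thm:main}(2) holds without inverting $2$. A derived equivalence over $Y$ would give an integral isometry. More importantly, the nilpotence in Proposition \ref{prop:nil} concerns classes and not objects. For instance, the kernel $\O_C \boxtimes \O_C$ of a flopping curve $C$ in an Atiyah flop has nonzero convolution powers of every order. So the method does not produce an invertible kernel, and it does not decide whether two small crepant resolutions are derived equivalent.

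\end{document}
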